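\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hold}{\operatorname{H\ddot{o}ld}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\title[H\"older curves]{H\"older curves: sharp Hahn--Mazurkiewicz and traveling salesman theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A75, 26B35; Secondary 28A80, 30L99, 54F15}
\keywords{H\"older curve, sharp H\"older exponent, Hahn--Mazurkiewicz theorem, traveling salesman problem, iterated function system}

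\begin{document}

\begin{abstract}
For every $s\geq 1$ we characterize the images of $[0,1]$ under $(1/s)$-H\"older maps. A continuum is such an image if and only if it carries a finite measure that gives mass at least $r^s$ to the central component of every ball of radius $r$. We also give a necessary and sufficient condition for a compact set to lie in a $(1/s)$-H\"older curve. Both theorems hold in all metric spaces and determine the best H\"older constant up to a factor depending only on $s$. In particular, every connected attractor of an iterated function system of similarity dimension $s$ is a $(1/s)$-H\"older curve.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Which spaces can be traced by a curve of prescribed roughness? Picture a traveler who must visit every point of a country in finite time, under the rule that a displacement of size $r$ has to take at least $r^s$ units of time. For $s=1$ the rule is a speed limit. For $s>1$ she may move as fast as she likes, so long as she keeps doubling back. A bare road is then expensive, whereas a road lined with side streets can be free, because the time she has to spend in the side streets anyway slows her progress. But she may need to come back along the same road, and the side streets have side streets of their own. If she wastes a fixed amount of time at every scale, the trip never ends.

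Two classical theorems frame the question. By a \emph{continuum} we mean a compact connected metric space with more than one point. According to Hahn and Mazurkiewicz, a continuum is a continuous image of $[0,1]$ exactly when it is locally connected; see \cite{Sagan}. According to Wa\.zewski, it is a Lipschitz image of $[0,1]$ exactly when its one-dimensional Hausdorff measure is finite; see \cite{AO17}. Between these extremes lie the H\"older maps. For $s\geq1$, let $\Hold_{1/s}(f)$ be the least $H\in[0,\infty]$ such that
\[
d(f(t),f(t'))\leq H\abs{t-t'}^{1/s}\quad\text{for all $t$ and $t'$}.
\]
A \emph{$(1/s)$-H\"older curve} is the image of $[0,1]$ under a map with $\Hold_{1/s}(f)<\infty$.

For any pair of spaces one can ask for the critical exponent of a H\"older map from the first onto the second, and whether that exponent is attained. Badger and Palmer \cite{BP26} recently showed that it is attained for every pair of cubes, which solves a problem of Arnold; see also Shchepin \cite{Shc26}. Their surfaces are assembled from copies of one fractal curve, parameterized at its critical exponent. Here we answer both questions when the domain is an interval and the target is arbitrary.

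There is a simple necessary condition. Let $B(x,r)$ denote a closed ball, and let $\Gamma(x,r)$ be the connected component of $B(x,r)$ that contains $x$. Suppose that $f$ maps $[0,1]$ onto $X$ with $\Hold_{1/s}(f)=H<\infty$, and let $\mu$ be $H^s$ times the push-forward of Lebesgue measure. If $x=f(t)$ and $r\leq\diam X\leq H$, then $f$ carries an interval of length $(r/H)^s$ containing $t$ into $\Gamma(x,r)$. Hence
\begin{equation}\label{eq:mass}
\mu(\Gamma(x,r))\geq r^s\quad\text{for all $x\in X$ and $0<r\leq\diam X$}.
\end{equation}
Any measure satisfying \eqref{eq:mass} has total mass at least
\begin{equation}\label{eq:packing}
P_s(X):=\sup\Bigl\{\sum_i r_i^s:\ \text{the sets $\Gamma(x_i,r_i)$ are disjoint},\ 0<r_i\leq\diam X\Bigr\}.
\end{equation}
Our first theorem says that there is no other obstruction.

\begin{theorem}\label{thm:main}
Let $s\geq1$ and let $X$ be a continuum. The following are equivalent.
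\begin{enumerate}
\item[(a)] $X$ is a $(1/s)$-H\"older curve.
\item[(b)] $P_s(X)<\infty$.
\item[(c)] $X$ carries a finite Borel measure $\mu$ satisfying \eqref{eq:mass}.
\end{enumerate}
The infimum $H$ of $\Hold_{1/s}(f)$ over surjections $f\colon[0,1]\to X$ satisfies
\[
P_s(X)\leq H^s\leq C\,P_s(X),
\]
where $C$ depends only on $s$. Moreover, for every $\mu$ as in \textup{(c)} there is a surjection $f\colon[0,\mu(X)]\to X$ with $\Hold_{1/s}(f)\leq C$ that pushes Lebesgue measure forward to $\mu$.
\end{theorem}

No doubling condition is assumed. Self-similar measures satisfy \eqref{eq:mass} up to a constant, and this gives the following.

\begin{cor}\label{cor:ifs}
Let $\phi_1,\ldots,\phi_k$ be contractions of a complete metric space with Lipschitz constants $L_i\in(0,1)$, and let $\sum_i L_i^s=1$. If the attractor is connected, then it is a $(1/s)$-H\"older curve.
\end{cor}

The H\"older traveling salesman problem \cite{BNV19} asks which sets are \emph{contained} in a $(1/s)$-H\"older curve. Now the traveler may jump across gaps, and we have to count the jumps. Let $E$ be a compact metric space of diameter $D>0$ and let $\mu$ be a finite Borel measure on $E$. Write $\Gamma_t(x,r)$ for the set of points that can be reached from $x$ by a finite sequence in $B(x,r)$ with steps of length at most $t$. This set is closed. We call it \emph{light} if
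\[
t\leq r\leq D\quad\text{and}\quad\mu(\Gamma_t(x,r))<r^s.
\]
Let $N_\mu(t)$ be the supremum of the number of pairwise disjoint light sets $\Gamma_t(x_i,r_i)$, and put
\begin{equation}\label{eq:Sigma}
\Sigma_s(E,\mu):=\mu(E)+\sum_{j=0}^\infty(2^{-j}D)^s\,N_\mu(2^{-j}D).
\end{equation}

\begin{theorem}\label{thm:tst}
Let $s\geq1$. A compact metric space $E$ with more than one point is a $(1/s)$-H\"older image of a subset of $[0,1]$ if and only if $\Sigma_s(E,\mu)<\infty$ for some $\mu$. The infimum $H$ of the H\"older constants of such surjections satisfies
\[
\tfrac16\inf_\mu\Sigma_s(E,\mu)\leq H^s\leq C\inf_\mu\Sigma_s(E,\mu),
\]
where $C$ depends only on $s$. If $E$ lies in a Banach space, then the same condition holds if and only if $E$ is contained in a $(1/s)$-H\"older curve in that space.
\end{theorem}

We prove both theorems in Sections~\ref{sec:trees} and~\ref{sec:cells}. Section~\ref{sec:further} contains the corollaries, an example, and two questions.

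To our knowledge, no geometric characterization of $(1/s)$-H\"older curves was known for any $s>1$. Hausdorff measure does not provide one. The difficulty was studied by Mart\'in and Mattila \cite{MM00}, and Badger, Naples, and Vellis \cite{BNV19} constructed Ahlfors $s$-regular curves with no $(1/s)$-H\"older parameterization. The known sufficient conditions are of three kinds. The first is self-similarity. Remes \cite{Remes98} proved Corollary~\ref{cor:ifs} for Euclidean similarities with the open set condition. Badger and Vellis \cite{BV21} extended this to self-similar sets of positive $s$-dimensional measure in metric spaces, and for general contractions they reached every exponent below $1/s$. The second is summability of covering numbers \cite{BV19,BZ20,BK24}, which fails for regular sets at the critical exponent. The third is flatness, as in the H\"older version \cite{BNV19} of the sufficient half of Jones' traveling salesman theorem \cite{Jones90}.

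Balka and Keleti \cite{BK24} proved that $E$ is a $(1/s)$-H\"older image of a subset of $[0,1]$ precisely when its finite subsets admit orderings of uniformly bounded $s$-variation. This reduces the problem to finding good orderings. Theorem~\ref{thm:tst} evaluates their quantity, up to a constant factor, in terms that involve no ordering.

Like the constructions in \cite{Remes98} and \cite{BNV19}, ours approximates the space by a tree and then tours the tree. Both steps have to be done without a loss that accumulates over scales. In Proposition~\ref{prop:tree} we travel along each arc of a tree at most eight times, and we share the side branches among the eight trips by a coloring lemma from combinatorial geometry \cite{Asi13}. Tall side branches are entered twice, once for a short visit that slows the curve down and once for a complete tour. In Proposition~\ref{prop:curve} we find a tree to which this applies, by building nested partitions into connected cells of large measure. Lemma~\ref{lem:count} bounds the number of long edges that the tree needs.

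\section{Parameterization of weighted trees}\label{sec:trees}

In Sections~\ref{sec:trees} and~\ref{sec:cells} the exponent $s\geq1$ is fixed, $b:=\lceil8^s\rceil$, and $C$ denotes constants that depend only on $s$.

A \emph{weighted tree} is a finite topological tree $T$ with at least one edge, equipped with a continuous pseudometric $d$ and a finite Borel measure $\sigma$ that has no atoms and is positive on every nondegenerate arc. For distinct $x,y\in T$, let $[x,y]$ and $(x,y)$ be the closed and open arcs between them, and let $T(x,y)$ be the component of $T\setminus\{x,y\}$ that contains $(x,y)$. The \emph{occupation measure} of a path is the push-forward of Lebesgue measure under it.

\begin{prop}\label{prop:tree}
Let $T$ be a weighted tree such that
\begin{equation}\label{eq:between}
\sigma(T(x,y))\geq d(x,y)^s\quad\text{for all distinct }x,y\in T.
\end{equation}
Put $c:=\frac1{22}(44b)^{-s}$. There is a continuous surjection $w\colon[0,\sigma(T)]\to T$ with occupation measure $\sigma$ such that $\Hold_{1/s}(w)\leq10c^{-1/s}$.
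\end{prop}

It is not enough to walk once around a planar drawing of $T$, since such a walk runs down the leftmost arc without entering any side branch. We will distribute the side branches among several trips by means of the following case of a theorem of Asinowski et al.\ \cite{Asi13}. We include their short argument.

\begin{lemma}\label{lem:color}
Suppose that the elements of a finite linearly ordered set arrive one at a time, in any order. The set can be colored with $8$ colors so that, at every stage, any $22$ elements that are consecutive among those that have arrived show all $8$ colors.
\end{lemma}

\begin{proof}
We maintain a partial coloring of the elements that have arrived, such that any $22$ consecutive ones show all colors and any two of the same color have at least $7$ elements between them. A new element arrives uncolored, which preserves the second property. Consider the colors $i$ in turn. If the first property now fails for $i$, then it fails on a single maximal run without color $i$, of length exactly $22$. Each of the other $7$ colors occurs at most once among the middle $8$ elements of the run, so one of these elements is uncolored. Giving it color $i$ restores the first property for $i$ and preserves the second. At the end, color the remaining elements arbitrarily.
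\end{proof}

Fix $T$ as in Proposition~\ref{prop:tree}. A \emph{branch} with \emph{root} $o$ is the closure of a component of $T\setminus\{o\}$, where $o$ is a vertex. We generate a family of branches, starting from $T$ itself rooted at a leaf. Let $B$ be a member of the family with root $o$, and put $h(B):=\max_{y\in B}d(o,y)$. Since $T(o,y)\subset B$ for every $y\in B\setminus\{o\}$,
\begin{equation}\label{eq:height}
h(B)^s\leq\sigma(B).
\end{equation}
Choose an arc $P$ from $o$ to another leaf of $B$ that passes through a point at distance $h(B)$ from $o$. We call $P$ the \emph{spine} of $B$. The closures of the components of $B\setminus P$ are the \emph{children} of $B$, and we add them to the family. Each child is a branch with fewer edges than $B$, rooted at an interior point of $P$. For $x\in P$ put
\[
a(x):=\max\{d(o,u):u\in[o,x]\}.
\]
A child $B'$ rooted at $x$ receives the \emph{allowance} $\rho(B'):=a(x)/2$. It is \emph{short} if $h(B')\leq\rho(B')$ and \emph{tall} otherwise. We regard $T$ as short. If $B$ is tall, let $z_B$ be the first point of $P$ with $d(o,z_B)=\rho(B)$, so that $a(z_B)=\rho(B)$. If $B$ is short, let $z_B:=o$.

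Order the children of $B$ by the position of their roots along $P$, breaking ties arbitrarily. Let them arrive in order of nonincreasing measure, and color them with $1,\ldots,8$ by Lemma~\ref{lem:color}.

By induction on the number of edges, we now define two closed paths in $B$ based at $o$, the \emph{tour} and the \emph{probe}. The \emph{detour} of a child is its tour if the child is short and its probe if the child is tall. There are eight \emph{passes} $\pi_1,\ldots,\pi_8$ of $B$. The \emph{range} of the first six is $P$, and the range of the last two is $[o,z_B]$. Odd passes move away from $o$ and even passes move toward $o$. They obey two rules.
\begin{enumerate}
\item[(i)] The pass $\pi_i$ spends time $\sigma(J)/8$ in each subarc $J$ of its range. On reaching the root of a child of color $i$, it runs the detour of that child before continuing.
\item[(ii)] The pass $\pi_3$ also does whatever is left over. It spends additional time $\sigma(J)/4$ in each subarc $J$ beyond $z_B$. It runs the detours of the children of colors $7$ and $8$ rooted beyond $z_B$, and it runs the tours of all tall children.
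\end{enumerate}
The tour of $B$ is the concatenation $\pi_1\pi_2\cdots\pi_6$, and the probe of $B$ is $\pi_7\pi_8$. The probe of a short branch has duration zero.

\begin{lemma}\label{lem:basic}
The occupation measures of the tour and the probe of $B$ add up to $\sigma|_B$. In particular, the tour of a short branch $B$ has duration $\sigma(B)$. The detour of a child $B'$ stays within distance $2\rho(B')$ of the root of $B'$.
\end{lemma}

\begin{proof}
Together the eight passes spend time $\sigma(J)$ in each subarc $J$ of the spine, run the tour of each child once, and run the probe of each tall child once. The first claim follows by induction. The last claim is clear if $B'$ is short. If $B'$ is tall, then each point of its probe is either a point $x$ of its spine with $a(x)\leq\rho(B')$ or lies on a detour rooted at such a point. By induction, its distance from the root of $B'$ is at most $a(x)+2\cdot a(x)/2\leq2\rho(B')$.
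\end{proof}

The main estimate says that every pass collects its share of the mass in \eqref{eq:between}, with a constant that does not deteriorate from one generation to the next.

\begin{lemma}\label{lem:speed}
Let $x$ and $y$ be distinct points in the range of a pass $\pi_i$ of $B$. The time $\tau$ that $\pi_i$ spends in $(x,y)$ and on the detours of color $i$ rooted in $(x,y)$ is at least $c\,d(x,y)^s$.
\end{lemma}

\begin{proof}
We use induction on the number of edges of $B$. Assume that $x$ precedes $y$ on the spine and that $r:=d(x,y)>0$. Choose $x'\in(x,y)$ with $d(x,x')=r/2$. Then $d(x',y)\geq r/2$ and $a(x')\geq r/4$. List the children rooted in $(x',y)$ as $B_1,\ldots,B_N$ in order of arrival, so that their measures are nonincreasing. Each has allowance at least $r/8$. These children form an interval in the order along the spine. By Lemma~\ref{lem:color},
\begin{equation}\label{eq:share}
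\text{at least $j$ of $B_1,\ldots,B_{22j}$ have color $i$ whenever $22j\leq N$.}
\end{equation}

Call $B_l$ \emph{large} if $\sigma(B_l)\geq(r/8)^s$. The detour of a large child lasts at least $c(r/8)^s$. Indeed, if $B_l$ is short, then the detour lasts $\sigma(B_l)$. If $B_l$ is tall, then the inductive hypothesis, applied to its seventh pass, shows that the detour lasts at least $c\rho(B_l)^s$. Thus, if at least $b$ large children have color $i$, then $\tau\geq bc(r/8)^s\geq cr^s$.

Suppose instead that fewer than $b$ large children have color $i$. Let $j\geq b$ and $22j\leq N$. The $j$-th child of color $i$ in the list is not large, so it is short by \eqref{eq:height}, and the duration of its detour equals its measure. By \eqref{eq:share}, that measure is at least
\[
\sigma(B_{22j})\geq\frac1{22}\sum_{22j\leq l<22(j+1)}\sigma(B_l),
\]
where terms with $l>N$ are omitted. Hence the detours of color $i$ last at least $\frac1{22}\sum_{l\geq22b}\sigma(B_l)$ in total. The roots of the children $B_l$ with $l<22b$ cut $[x',y]$ into at most $22b$ arcs, and one of these has endpoints $u,v$ with $d(u,v)\geq r/(44b)$. The set $T(u,v)$ is covered by $(u,v)$ and the children $B_l$ with $l\geq22b$. Therefore,
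\[
\tau\geq\frac18\sigma((u,v))+\frac1{22}\sum_{l\geq22b}\sigma(B_l)\geq\frac1{22}\sigma(T(u,v))\geq\frac1{22}\Bigl(\frac r{44b}\Bigr)^s=cr^s.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ends}
Let $\ell\colon[0,L]\to B$ be the tour or the probe of $B$. For all $t\in[0,L]$,
\[
d(\ell(t),o)\leq2c^{-1/s}\min\{t,L-t\}^{1/s}.
\]
\end{lemma}

\begin{proof}
Suppose that at time $t$ the first pass of $\ell$ is at a point $x$ of the spine or on a detour rooted at $x$. Then $d(\ell(t),o)\leq2a(x)$ by Lemma~\ref{lem:basic}. The pass has already reached a point of the spine at distance $a(x)$ from $o$, so $t\geq c\,a(x)^s$ by Lemma~\ref{lem:speed}.

Suppose next that the first pass has ended by time $t$, and let $e$ be the far end of its range. Then $t\geq c\,a(e)^s$. All of $\ell$ stays within $2a(e)$ of $o$, because $a(e)=h(B)$ for a tour and $a(e)=\rho(B)$ for the probe of a tall branch. In both cases $d(\ell(t),o)\leq2(t/c)^{1/s}$. The same argument, applied to the last pass with time reversed, gives the bound with $L-t$.
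\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Let $w$ be the tour of $T$. Its occupation measure is $\sigma$ by Lemma~\ref{lem:basic}, and so $w$ is onto. We show by induction that every tour or probe $\ell$ satisfies $\Hold_{1/s}(\ell)\leq10c^{-1/s}$. Let $t<t'$. If $t$ and $t'$ both fall within one tour or probe of a child, then the inductive hypothesis applies. Otherwise, let $t_1$ be the time at which the child's tour or probe containing $t$ ends, with $t_1:=t$ if there is none. Let $t_2$ be the time at which the child's tour or probe containing $t'$ begins, with $t_2:=t'$ if there is none. Then $t\leq t_1\leq t_2\leq t'$.

Put $\delta:=c^{-1/s}(t'-t)^{1/s}$. By Lemma~\ref{lem:ends}, the displacement over each of $[t,t_1]$ and $[t_2,t']$ is at most $2\delta$. The interval $[t_1,t_2]$ splits into at most six intervals, during each of which a single pass moves between two points of the spine. By Lemma~\ref{lem:speed}, the displacement over each of these is at most $\delta$. The total is at most $10\delta$.
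\end{proof}

\section{Nested partitions and the H\"older curve}\label{sec:cells}

The sufficiency in both theorems comes from the following statement.

\begin{prop}\label{prop:curve}
Let $E$ be a compact set with more than one point in a Banach space, and suppose that $\Sigma:=\Sigma_s(E,\mu)<\infty$. There is a map $f$ from an interval $[0,L]$ into the Banach space such that
\[
L\leq C\Sigma,\qquad\Hold_{1/s}(f)\leq C,\qquad E\subset f([0,L]).
\]
If $E$ is connected and has no light sets, then we can arrange that $f([0,L])=E$ and that the occupation measure of $f$ is $\mu$.
\end{prop}

\subsection{Connected partitions}\label{subsec:partition}

We need to divide a graph into connected pieces that are small in diameter and large in measure. Distances will not be measured along the graph, so Voronoi cells may be disconnected. We use the next lemma instead. Its sequence of scales, on which measure drops much faster than diameter, is similar to one used by Papasoglu \cite{Pap23} to bound asymptotic dimension.

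\begin{lemma}\label{lem:partition}
Let $m,r>0$ and let $q\geq1$ be an integer. Let $G$ be a finite graph whose vertex set carries a pseudometric and a measure. Suppose that every vertex has measure at least $mb^{-q}$ and lies in a connected set of diameter at most $r$ and measure at least $m$. Then the vertices can be partitioned into connected sets of diameter at most $b\,6^qr$ and measure at least $m$.
\end{lemma}

\begin{proof}
For $0\leq i\leq q$ put $\delta_i:=6^{q-i}r$. Call a connected set \emph{$i$-good} if it has diameter at most $\delta_i$ and measure at least $mb^{-i}$. Choose a maximal disjoint family of $0$-good sets, called \emph{cores}. We enlarge the cores in $q$ phases, keeping them connected and disjoint, so that the set $W_i$ of vertices unassigned after phase $i$ contains no $i$-good set. This holds for the complement $W_0$ of the cores. Since single vertices are $q$-good, $W_q$ will be empty.

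In phase $i$, choose a maximal disjoint family $\mathcal A$ of $i$-good subsets of $W_{i-1}$. Every vertex lies in a $0$-good set of diameter at most $r$, and such a set meets a core. So for each $A\in\mathcal A$ there is a path of diameter at most $r$ from $A$ to a vertex $u_A\notin W_{i-1}$, with all its other vertices in $W_{i-1}$. Let $A^+$ be the union of $A$ and these other vertices. Both $A^+$ and $A^+\cup\{u_A\}$ are connected and have diameter at most $2\delta_i$.

The union of the sets $B^+$ that meet a given $A^+$ is a connected subset of $W_{i-1}$ of diameter at most $6\delta_i=\delta_{i-1}$. Its measure is therefore less than $mb^{1-i}$, and fewer than $b$ sets $B\in\mathcal A$ take part in it. By greedy coloring, $\mathcal A$ splits into $b$ subfamilies, in each of which the sets $A^+$ are disjoint. We treat the subfamilies in $b$ rounds. For $A$ in the current subfamily, each component of the unassigned part of $A^+$ is adjacent to a vertex of $A^+\cup\{u_A\}$ that was assigned before this round. Assign the component to the same core as that vertex. After $b$ rounds every member of $\mathcal A$ has been assigned, so $W_i$ contains no $i$-good set.

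Each round of phase $i$ increases the greatest distance from an assigned vertex to its core by at most $2\delta_i$. In the end that distance is at most $2b\sum_{i=1}^q\delta_i\leq\frac25b\,6^qr$. The pieces have diameter at most $(1+\frac45b)6^qr\leq b\,6^qr$.
\end{proof}

\subsection{Cells and links}\label{subsec:cells}

Fix $E$ and $\mu$ as in Proposition~\ref{prop:curve}. After rescaling the metric and the measure, we may assume that $\diam E=1$. Let $\cD:=\{2^{-j}:j\geq0\}$.

For each $t\in\cD$, run through the radii $r=t,2t,\ldots,1$. At each radius, keep selecting light sets $\Gamma_t(z,r)$ disjoint from those already selected for this $t$, until no more can be found. Let $Z_t$ be the set of their centers, so that $\#Z_t\leq N_\mu(t)$. A light set $\Gamma_t(x,r)$ with $r\in\cD$ meets a selected set of radius at most $r$. Thus, for $r,t\in\cD$ with $t\leq r$,
\begin{equation}\label{eq:sites}
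\mu(\Gamma_t(x,r))<r^s\quad\Longrightarrow\quad\Gamma_t(x,3r)\cap Z_t\neq\emptyset.
\end{equation}
Let $\nu$ be the measure obtained from $\mu$ by adding an atom of mass $t^s$ at each point of $Z_t$, for every $t\in\cD$. Then $\nu(E)\leq\Sigma$, and \eqref{eq:sites} gives
\begin{equation}\label{eq:balls}
\nu(\Gamma_t(x,3t))\geq t^s\quad\text{for all $x\in E$ and $t\in\cD$}.
\end{equation}

Choose an integer $q=q(s)$ so large that
\[
102\,b\,6^q+2\leq8^q=:\Lambda,
\]
and put $r_k:=\Lambda^{-k}$. Note that $b^qr_{k+1}^s\geq r_k^s$. Fix an integer $n\geq1$. We construct finite Borel partitions $\cP_n,\cP_{n-1},\ldots,\cP_0$ of $E$, each refining the next, whose \emph{cells} satisfy
\begin{equation}\label{eq:cells}
\diam Q\leq r_{k-1}\quad\text{and}\quad\nu(Q)\geq r_k^s\qquad\text{for all }Q\in\cP_k.
\end{equation}
In each cell $Q$ we choose a point $x_Q$. Along the way we select \emph{links}. A link between two cells is a pair consisting of one point from each, and its \emph{length} is the distance between the two points.

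Let $\cP_n$ be a Voronoi partition for a maximal set of points at mutual distances greater than $6r_n$. Its cells have diameter at most $12r_n$ and contain balls of radius $3r_n$, so \eqref{eq:cells} follows from \eqref{eq:balls}.

Once $\cP_k$ is defined, and for $t\in\cD$, let $d_{k,t}(x,y)\in[0,\infty]$ be the infimum of the diameters of finite sequences from $x$ to $y$ in which every step either has length at most $t$ or stays in one cell of $\cP_k$. This function satisfies the triangle inequality, and
\begin{equation}\label{eq:chain}
d\leq d_{k,t}\leq d_{k+1,t},\qquad d_{k,t}(x,y)\leq2r\quad\text{for all }y\in\Gamma_t(x,r).
\end{equation}

Suppose that $0\leq k<n$ and that $\cP_{k+1}$ has been constructed. For $Q\in\cP_{k+1}$ and $t\in\cD$, let $\cV_t(Q)$ be the family of cells of $\cP_{k+1}$ that meet
\[
\{y\in E:d_{k+1,t}(x_Q,y)<50r_k\}.
\]
The union of this family has diameter at most $102r_k$, and the family can be connected by links of length at most $t$. We say that $Q$ is \emph{$t$-poor} if the union has $\nu$-measure less than $r_k^s$. By \eqref{eq:balls} and \eqref{eq:chain}, this can only happen when $t<r_k$.

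Let $t(Q)$ be the least $t\in\cD$ such that $t\geq r_n$ and $Q$ is not $t$-poor. Starting from $Q$, attach cells of $\cV_{t(Q)}(Q)$ one at a time by links of length at most $t(Q)$, and stop when their total measure reaches $r_k^s$. This takes fewer than $b^q$ links. The links obtained from all $Q$ make $\cP_{k+1}$ into a graph. Apply Lemma~\ref{lem:partition} to this graph with the pseudometric $d(x_Q,x_{Q'})$, the measure $\nu$, $m=r_k^s$, and $r=102r_k$. Let $\cP_k$ consist of the unions of the resulting pieces. These have diameter at most $(102\,b\,6^q+2)r_k\leq r_{k-1}$, so \eqref{eq:cells} holds. In each piece we keep a spanning tree of links, and we discard the other links of this level.

Finally, join the cells of $\cP_0$ by a spanning tree of links. There are fewer than $\Sigma$ of these links, and each has length at most $1$. If $E$ is connected, we take them to have length at most $r_n$.

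\subsection{Counting the long links}\label{subsec:count}

Call a link \emph{long} if its length exceeds $r_n$. The next lemma shows that the points of $Z_t$ account for the $t$-poor cells on all levels at once.

\begin{lemma}\label{lem:count}
For each $t\in\cD$, the total number of $t$-poor cells in $\cP_1,\ldots,\cP_n$, counted level by level, is at most $b^q\bigl(3N_\mu(t)+2\mu(E)\bigr)$.
\end{lemma}

\begin{proof}
Write $d_k:=d_{k,t}$. We follow two quantities through the levels. Let $\kappa_k$ be the number of \emph{$k$-classes}, that is, classes of the equivalence relation $d_k<\infty$. The distinct sets $\Gamma_t(x,1)$ partition $E$, and each lies in one $n$-class. Each of them is light or has $\mu$-measure at least $1$. Hence $\kappa_n\leq N_\mu(t)+\mu(E)$. For $-1\leq k<n$, let $p_k$ be the largest size of a subset of $Z_t$ whose mutual $d_{k+1}$-distances exceed $r_k$. Then $p_{n-1}\leq N_\mu(t)$.

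Fix $0\leq k<n$. Choose a maximal family $\mathcal B$ of $t$-poor cells in $\cP_{k+1}$ whose points $x_Q$ have mutual $d_{k+1}$-distances at least $50r_k$. Every $t$-poor cell of this level belongs to $\cV_t(Q)$ for some $Q\in\mathcal B$, and each such family has fewer than $b^q$ members. By telescoping, it suffices to prove that
\begin{equation}\label{eq:telescope}
\#\mathcal B\leq2(\kappa_{k+1}-\kappa_k)+(p_k-p_{k-1}).
\end{equation}
Both differences are nonnegative by \eqref{eq:chain}. So we may assume that $\mathcal B\neq\emptyset$, and then $t<r_k$. Call $Q\in\mathcal B$ \emph{isolated} if the whole $(k+1)$-class of $x_Q$ lies within $d_{k+1}$-distance $14r_k$ of $x_Q$.

The isolated members of $\mathcal B$ lie in distinct $(k+1)$-classes, each of $\nu$-measure less than $r_k^s$. Every $k$-class contains a cell of $\cP_k$ and so has measure at least $r_k^s$. Thus each of these $(k+1)$-classes merges with another one on level $k$. It follows that at most $2(\kappa_{k+1}-\kappa_k)$ members of $\mathcal B$ are isolated.

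Let $Q\in\mathcal B$ not be isolated. The steps allowed in the definition of $d_{k+1}$ have length at most $r_k$, so there is a point $y$ with $14r_k<d_{k+1}(x_Q,y)\leq15r_k$. The sets $\Gamma_t(x_Q,r_k)$ and $\Gamma_t(y,r_k)$ are covered by $\cV_t(Q)$ and hence are light. By \eqref{eq:sites} and \eqref{eq:chain}, there are $z_Q,z_Q'\in Z_t$ within $d_{k+1}$-distance $6r_k$ of $x_Q$ and $y$, respectively. In the metric $d_{k+1}$, these two points are more than $2r_k$ apart and both lie within $21r_k$ of $x_Q$.

Take a set $Y\subset Z_t$ that realizes $p_{k-1}$. Its mutual $d_{k+1}$-distances exceed $r_{k-1}\geq50r_k$. For each $Q\in\mathcal B$ that is not isolated, at most one point of $Y$ lies within $d_{k+1}$-distance $22r_k$ of $x_Q$. Remove all such points, and then insert all the points $z_Q$ and $z_Q'$. The mutual $d_{k+1}$-distances in the new set exceed $r_k$, and each $Q$ has increased the size by at least one. So at most $p_k-p_{k-1}$ members of $\mathcal B$ are not isolated. This proves \eqref{eq:telescope}.
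\end{proof}

A cell $Q$ produces a long link only if $t(Q)>r_n$, in which case $Q$ is $(t(Q)/2)$-poor. Counting also the links between the cells of $\cP_0$, we obtain
\begin{equation}\label{eq:cost}
\sum_{\text{long links}}(\text{length})^s\leq\Sigma+b^{2q}\sum_{t\in\cD}(2t)^s\bigl(3N_\mu(t)+2\mu(E)\bigr)\leq C\Sigma.
\end{equation}
If $E$ is connected and has no light sets, then $\nu=\mu$, no cell is poor, and no link is long.

\subsection{Assembling the curve}\label{subsec:assemble}

Regard each link that we kept as an edge between the two cells of $\cP_n$ that contain its points. This gives a tree with vertex set $\cP_n$, in which the vertices contained in any one cell of $\cP_k$ span a subtree. Choose a root vertex. Then attach one new \emph{pendant} edge at every vertex, and call the result $T$.

Let $\iota$ be the map from $T$ into the Banach space that sends each vertex $Q$ to $x_Q$, is affine on link edges, and is constant on pendant edges. Give $T$ the pseudometric $d(x,y):=\lVert\iota(x)-\iota(y)\rVert$, and write $\abs e$ for the diameter of an edge $e$. A link of length $l$ gives an edge with $\abs e\leq l+2r_{n-1}\leq3\Lambda\max\{l,r_n\}$.

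Define a measure $\sigma$, uniform on each edge, as follows. Each vertex $Q$ puts mass $\nu(Q)/2$ on its pendant edge and mass $\nu(Q)/2$ on the edge to its parent, except that the root puts all its mass on its pendant edge. Each long link of length $l$ puts additional mass $l^s$ on its edge. By \eqref{eq:cells} and \eqref{eq:cost},
\begin{equation}\label{eq:edges}
\sigma(T)\leq C\Sigma\qquad\text{and}\qquad\sigma(e)\geq\tfrac12\bigl(\abs e/3\Lambda\bigr)^s\quad\text{for every edge $e$}.
\end{equation}

\begin{lemma}\label{lem:between}
For all distinct $x,y\in T$, we have $\sigma(T(x,y))\geq\frac12\bigl(d(x,y)/4\Lambda^2\bigr)^s$.
\end{lemma}

\begin{proof}
Put $\delta:=d(x,y)\leq1$, and assume that $\delta>0$. If some edge $e$ meets $[x,y]$ in a segment of diameter at least $\delta/5$, then \eqref{eq:edges} and $s\geq1$ show that this segment has measure at least
\[
\frac{\delta}{5\abs e}\cdot\frac12\Bigl(\frac{\abs e}{3\Lambda}\Bigr)^s\geq\frac12\Bigl(\frac{\delta}{15\Lambda}\Bigr)^s,
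\]
which is enough. Otherwise, take a point of $[x,y]$ at distance $\delta/2$ from $x$. It lies on a link edge that is contained in $(x,y)$ and has diameter less than $\delta/5$. An endpoint $v$ of this edge is at distance greater than $\delta/4$ from both $x$ and $y$.

Let $k$ be the least integer with $r_{k-1}\leq\delta/4$, so that $k>0$ and $r_k>\delta/4\Lambda^2$. If $k\leq n$, let $T'$ be the subtree spanned by the vertices in the same cell of $\cP_k$ as $v$, together with their pendant edges. If $k>n$, let $T'$ be the pendant edge at $v$. In both cases $T'$ is connected, contains $v$, and has diameter at most $\delta/4$. Hence $T'\subset T(x,y)$. Finally, $\sigma(T')\geq r_k^s/2$ by \eqref{eq:cells}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
By Lemma~\ref{lem:between}, we may apply Proposition~\ref{prop:tree} to $T$ with a constant multiple of $d$. Composing the resulting path with $\iota$ gives a map $f_n$ on $[0,\sigma(T)]$ with $\Hold_{1/s}(f_n)\leq C$ that passes within $r_{n-1}$ of every point of $E$. Extend the maps $f_n$ by constants to a common interval $[0,L]$ with $L\leq C\Sigma$. They take values in the closed convex hull of $E$, which is compact. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a map $f$ with $\Hold_{1/s}(f)\leq C$ whose image contains $E$.

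Suppose that $E$ is connected and has no light sets. Then $\sigma(T)=\mu(E)$ for every $n$, and we take $L=\mu(E)$. All edges have diameter at most $3r_{n-1}$, so $f$ takes values in $E$. The occupation measure of $f_n$ is obtained from $\mu$ by moving mass a distance at most $4r_{n-1}$. Therefore the occupation measure of $f$ is $\mu$.
\end{proof}

Every metric space embeds isometrically in a Banach space, so Proposition~\ref{prop:curve} is available in both of the following proofs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Section~\ref{sec:intro} we saw that (a) implies (c), that (c) implies (b), and that $P_s(X)\leq H^s$. Assume (c). Since $\Gamma(x,r)\subset\Gamma_t(x,r)$ for every $t>0$, there are no light sets. Proposition~\ref{prop:curve} now gives the last assertion of the theorem. Rescaling the domain to $[0,1]$ gives (a), with $H^s\leq C\mu(X)$.

It remains to show that (b) implies (c) with $\mu(X)\leq2\cdot6^sP_s(X)$. This is a Frostman-type construction for packings. Assume that $\diam X=1$ and fix $n$. Starting from the zero measure, run through the radii $r=2^{-n},2^{1-n},\ldots,1$. As long as some $x$ has the property that $\Gamma(x,3r)$ has current measure less than $r^s$, add an atom of mass $r^s$ at $x$.

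We claim that the total mass never exceeds $2P_s(X)$. Let $(x_1,R_1),\ldots,(x_N,R_N)$ be the centers and radii used so far, in order. Going backward from $N$, mark the index $i$ unless $x_i\in\Gamma(x_j,3R_j)$ for some marked $j>i$. If $i<j$ and $\Gamma(x_i,R_i)$ meets $\Gamma(x_j,R_j)$, then $x_i\in\Gamma(x_j,3R_j)$, because $R_i\leq R_j$. So the sets $\Gamma(x_j,R_j)$ with marked indices are disjoint, and the marked atoms have total mass at most $P_s(X)$. For each marked $j$, the earlier atoms in $\Gamma(x_j,3R_j)$ have total mass less than $R_j^s$. This accounts for all unmarked atoms and proves the claim.

The process therefore stops at a measure $\mu_n$ with $\mu_n(\Gamma(x,3r))\geq r^s$ for all $x$ and all $r\in\cD$ with $r\geq2^{-n}$. The sets $\Gamma(x,3r)$ are closed, so a weak limit $\mu_\infty$ of a subsequence satisfies the same inequality for all $r\in\cD$. Then $\mu:=6^s\mu_\infty$ satisfies \eqref{eq:mass}.
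\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tst}]
If $\Sigma_s(E,\mu)<\infty$, take $f$ from Proposition~\ref{prop:curve} and rescale its domain to $[0,1]$. Its image is a $(1/s)$-H\"older curve containing $E$, and its restriction to $f^{-1}(E)$ shows that $H^s\leq C\Sigma_s(E,\mu)$.

Conversely, suppose that a subset of $[0,1]$ maps onto $E$ with H\"older constant $H'$. After extending the map to the closure and rescaling, we have a compact set $A$ with $\{0,L\}\subset A\subset[0,L]$ and a surjection $f\colon A\to E$ such that
\[
d(f(a),f(a'))^s\leq\abs{a-a'},\qquad D^s\leq L\leq(H')^s.
\]
Call the components of $[0,L]\setminus A$ \emph{gaps}. Let $\lambda$ be Lebesgue measure on $A$ plus an atom of mass $\abs G$ at both endpoints of every gap $G$. Let $\mu$ be the push-forward of $\lambda$ under $f$, so that $\mu(E)\leq2L$.

Let $U=\Gamma_t(f(a),r)$ be light, and choose a closed interval $I\subset[0,L]$ of length $r^s$ that contains $a$. Then $f(A\cap I)\subset B(f(a),r)$. Every gap that meets $I$ has an endpoint in $I$, so $\lambda(A\cap I)\geq r^s$. Since $U$ is light, $f(A\cap I)\not\subset U$, and hence $I$ contains a gap longer than $t^s$. Take such a gap nearest to $a$. Its endpoint on the side of $a$ can be reached from $a$ within $A\cap I$ by steps of length at most $t^s$, so $f$ maps that endpoint into $U$. Disjoint light sets give distinct endpoints. Thus $N_\mu(t)\leq2\,\#\{G:\abs G>t^s\}$, and
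\[
\Sigma_s(E,\mu)\leq2L+2\sum_G\ \sum_{j:\,(2^{-j}D)^s<\abs G}(2^{-j}D)^s\leq2L+4\sum_G\abs G\leq6(H')^s.\qedhere
\]
\end{proof}

\section{Corollaries and H\"older constants}\label{sec:further}

\subsection{Attractors, regular spaces, and critical exponents}

\begin{proof}[Proof of Corollary~\ref{cor:ifs}]
Let $K$ be the attractor. We may assume that $D:=\diam K>0$. Then $s\geq\dim_HK\geq1$. By \cite{Hut81}, there is a probability measure $\mu$ on $K$ with $\mu=\sum_iL_i^s(\phi_i)_*\mu$. For a word $w=i_1\cdots i_n$, write $\phi_w:=\phi_{i_1}\circ\cdots\circ\phi_{i_n}$ and $L_w:=L_{i_1}\cdots L_{i_n}$. Then $\mu(\phi_w(K))\geq L_w^s$. Given $x\in K$ and $0<r\leq D$, follow an address of $x$ until the first word $w$ with $L_wD\leq r$. The set $\phi_w(K)$ is connected, contains $x$, and has diameter at most $r$. Therefore
\[
\mu(\Gamma(x,r))\geq L_w^s\geq\bigl(r\min_iL_i/D\bigr)^s,
\]
and a multiple of $\mu$ satisfies \eqref{eq:mass}.
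\end{proof}

A continuum has \emph{bounded turning} if, for some $\lambda\geq1$, any two points $x$ and $y$ lie in a connected set of diameter at most $\lambda d(x,y)$. Geodesic and quasiconvex spaces are examples. In this class the components can be replaced by balls.

\begin{cor}\label{cor:regular}
Let $X$ be a continuum of bounded turning and let $s\geq1$. Then $X$ is a $(1/s)$-H\"older curve if and only if $\sum_ir_i^s$ is bounded over all families of disjoint balls $B(x_i,r_i)$ with $r_i\leq\diam X$. If $X$ is Ahlfors $s$-regular, then some $(1/s)$-H\"older surjection $[0,1]\to X$ pushes Lebesgue measure forward to normalized $s$-dimensional Hausdorff measure.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main}, noting that $B(x,r/\lambda)\subset\Gamma(x,r)\subset B(x,r)$.
\end{proof}

Let $n_X(\varepsilon)$ be the least number of connected sets of diameter at most $\varepsilon$ that cover a continuum $X$, and put
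\[
\dim_SX:=\limsup_{\varepsilon\to0}\frac{\log n_X(\varepsilon)}{\log(1/\varepsilon)}\in[1,\infty].
\]
The following formula was proved for geodesic continua by Banakh and Tuncali \cite{BT07}, and for general continua up to a factor of $2$ in \cite{BMNS}.

\begin{cor}\label{cor:critical}
For every continuum $X$, the infimum of the numbers $s$ such that $X$ is a $(1/s)$-H\"older curve equals $\dim_SX$.
\end{cor}

\begin{proof}
A surjection $f\colon[0,1]\to X$ with $\Hold_{1/s}(f)=H$ gives $n_X(\varepsilon)\leq\lceil(H/\varepsilon)^s\rceil$, and so $\dim_SX\leq s$. Conversely, let $s>\dim_SX$. For each $\varepsilon=2^{-j}\diam X$ with $j\geq0$, place an atom of mass $(2\varepsilon)^s$ in each member of a cover that realizes $n_X(\varepsilon)$. The resulting measure is finite and satisfies \eqref{eq:mass}.
\end{proof}

\subsection{Subsets of H\"older curves}

The set $\Gamma_t(x,r)$ contains $B(x,t)$ when $t\leq r$, so $N_\mu(t)$ is at most the largest size of a $t$-separated subset of $E$. The choice $\mu=0$ in Theorem~\ref{thm:tst} therefore recovers the sufficient condition of \cite{BK24} in terms of covering numbers.

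Here is an example in the opposite direction. Let $E$ be the product of the middle-thirds Cantor set with $[0,1]$, in the supremum metric, and let $s=1+\log_32$ be its dimension. Given any finite measure $\mu$, fix $R\geq1$ with $R^{s-1}\geq6\mu(E)$. For large $k$, put $r:=R\,3^{-k}$ and take $t\in\cD$ with $3^{-k}/4\leq t<3^{-k}/2$. Steps of length $t$ cannot cross between the $2^k$ intervals of generation $k$. Hence there are at least $2^k/(3r)=3^{ks}/(3R)$ disjoint sets $\Gamma_t(x,r)$. At most $\mu(E)r^{-s}\leq3^{ks}/(6R)$ of them fail to be light, so $t^sN_\mu(t)\geq4^{-s}/(6R)$. The series \eqref{eq:Sigma} diverges, and $E$ lies in no $(1/s)$-H\"older curve. By contrast, the X-shaped fractals of \cite{BP26}, whose slices are also Cantor-like, are connected attractors and fall under Corollary~\ref{cor:ifs}.

\subsection{H\"older constants and higher-dimensional domains}

The factor by which our upper bound for $H$ exceeds $P_s(X)^{1/s}$ tends to infinity with $s$.

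\begin{question}
Is there an absolute constant $C_0$ such that $H\leq C_0P_s(X)^{1/s}$ for every continuum $X$ and every $s\geq1$?
\end{question}

Our method does not treat domains of dimension $m\geq2$. If $X$ is an $(m/s)$-H\"older image of $[0,1]^m$, then composition with a Peano curve shows that $P_s(X)<\infty$. The converse fails. The interval with the metric $\abs{x-y}^{1/m}$ has $P_m<\infty$, but every Lipschitz map from $[0,1]^m$ into it is constant.

\begin{question}
Let $2\leq m\leq s$. What must be added to the condition $P_s(X)<\infty$ in order to characterize the $(m/s)$-H\"older images of $[0,1]^m$?
\end{question}

\end{document}
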